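\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\head}[1]{\par\vspace{4mm}\noindent{\bf #1}\ }
\newcommand{\stopproof}{\hfill$\Box$\par}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Splitting of $k$-Buchsbaum bundles and nef bundles\\ of small rank on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $E$ be a vector bundle of rank $r$ on the complex projective space $\PP^n$,
$n\geq 2$. We write $H^i_*(E)=\bigoplus_t H^i(\PP^n,E(t))$, and $\m$ for the
irrelevant ideal of the coordinate ring. The bundle \emph{splits} if it is a direct
sum of line bundles. It is \emph{$k$-Buchsbaum} if
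$$\m^kH^i_*(E)=0\qquad\mbox{for }1\leq i\leq n-1 .$$
Every bundle is $k$-Buchsbaum for some $k$, and by Horrocks' theorem the
$0$-Buchsbaum bundles are exactly the split ones. Hartshorne \cite{H1}, \cite{H2}
asked whether a bundle must split when its rank is small compared with $n$. In rank
two this corresponds to his conjecture that smooth subvarieties of codimension two
in $\PP^n$, $n\geq 7$, are complete intersections.

We are concerned with this question for $k$-Buchsbaum bundles: given $k$ and $r$, do
all $k$-Buchsbaum bundles of rank $r$ on $\PP^n$ split once $n$ is large? Rank two
and codimension two were studied for $k\leq 2$ by Chang \cite{Ch}, Ellia and Sarti
\cite{ES}, and Kumar and Rao \cite{KR}. For rank two bundles on $\PP^3$ see
\cite{EG}, \cite{JM}, for related splitting criteria see \cite{MR}, and for the
structure of $1$-Buchsbaum bundles see \cite{Mi}. In arbitrary rank we know of no
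earlier answer, even for $k=1$.

Hartshorne's question has also been studied under positivity assumptions. Ancona,
Peternell and Wi\'sniewski \cite{APW} proved that a bundle of rank two on $\PP^n$,
$n\geq4$, splits if $\PP(E)$ is a Fano manifold. A smooth $X\subset\PP^n$ of
codimension two, $n\geq 6$, is a complete intersection if it lies on a hypersurface
of degree at most $n-2$, by Ran \cite{Ra}, or if $\deg X<(n-1)(n+5)$, by Holme and
Schneider \cite{HS}; see also \cite{EFG}. In all criteria of this kind known to us,
the first Chern class or the degree of the hypersurface is bounded linearly in $n$,
and $\deg X$ quadratically.

In this paper we pass beyond the linear range, in every rank. We show in (2.4) that a
nef bundle $E$ of rank $r\geq 2$ on $\PP^n$, $n\geq r^5$, splits if
$$c_1(E)\leq\frac{n^{3/2}}{r^5\log n}.$$
From this we answer the question above for all $k$ and $r$: by (3.2), a
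$k$-Buchsbaum bundle of rank $r$, with $k\geq1$, splits if
$$\frac{\sqrt n}{\log n}\geq 2kr^7 .$$
Fano bundles of any fixed rank also split for large $n$, see (2.7). In codimension two
and for $n\geq 30$, we show in (3.4) that a smooth $X\subset \PP^n$ is a complete
intersection if it lies on a hypersurface of degree less than $n^{3/2}/5$, or if
$$\deg X\leq n^3/25 .$$
We do not prove Hartshorne's conjecture itself, and we do not claim that the
exponents in these bounds are optimal.

The method is as follows. The spectral sequence of a Koszul complex, used in
\cite{MV} to bound the regularity of $k$-Buchsbaum modules, reduces the problem to
globally generated bundles with $c_1$ of order $kn$. This is too large for the
Babylonian tower argument of Barth and Van de Ven \cite{BV}, Tyurin \cite{Ty} and Sato
\cite{Sa}, which needs invariants that are small compared with $n$. We gain a factor
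of about $n$ from intersection numbers of high degree. For a nef bundle of fixed rank,
the imaginary parts of the Chern roots are $O(c_1/n)$. Moreover, a gap in the generic
splitting type that is large compared with $(c_1/n)\log n$ comes from a subbundle.
The tower argument then applies to the pieces between such gaps.

Section 2 contains these two estimates and the splitting theorem for nef bundles.
Section 3 treats $k$-Buchsbaum bundles and subvarieties of codimension two. Section 4
gives two examples and states two problems.

\section{Bounds on splitting types}

We work over $\CC$, with $n\geq 2$, and $\log$ is the natural logarithm. Chern classes
on $\PP^n$ are regarded as integers. For $r\leq n$, the \emph{Chern roots}
$\alpha_1,\dots,\alpha_r\in\CC$ of $E$ are defined by
$\sum c_i(E)z^i=\prod(1+\alpha_iz)$. The space $\PP(E)$ parametrizes quotients of
rank one, and $E$ is \emph{nef} if $\OO_{\PP(E)}(1)$ is nef. We use the following
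known results.

\begin{enumerate}
\item[(A)] (Horrocks; \cite{OSS}, I.2.3.) A bundle on $\PP^2$ with $H^1_*=0$ splits. A
bundle on $\PP^n$ splits if its restriction to some plane splits. Note also that an
extension of split bundles on $\PP^n$ splits, since $H^1_*(\OO)=0$.
\item[(B)] (Grauert--M\"ulich--Spindler; \cite{OSS}, II.2.1.4.) Suppose that $E$
restricts to $\bigoplus\OO(b_i)$, $b_1\geq\dots\geq b_r$, on a general line, and that
$b_j-b_{j+1}\geq2$. Then $E$ has a subsheaf of rank $j$ which is a subbundle near a
general line and restricts there to $\bigoplus_{i\leq j}\OO(b_i)$.
\item[(C)] (Fulton--Lazarsfeld; \cite{La}, Section 8.3.) If $E$ is nef on $\PP^n$, then
every Schur polynomial of degree at most $n$ in the Chern roots of $E$ is
non-negative.
\item[(D)] (\cite{La}, 1.4.41.) If $L$ is a nef line bundle on a projective variety of
dimension $N$, then $h^0(L^{\otimes p})=(L^N)\,p^N/N!+O(p^{N-1})$.
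\item[(E)] (Schoenberg \cite{Sc}.) Let $f=\sum c_iz^i$ be a real polynomial of degree
$\rho\geq1$ with $c_0>0$, and put $c_i=0$ for $i<0$ and $i>\rho$. If all minors of
order at most $p$ of the matrix $(c_{j-i})_{i,j\geq0}$ are non-negative, then $f$ has
no zero with $|\arg z|<\pi p/(\rho+p-1)$.
\end{enumerate}

\head{Definition 2.1.}
{\em Let $\ell$ be a line with $E|_\ell\cong\bigoplus\OO(a_i)$, $a_1\geq\dots\geq a_r$.
We call $(a_1,\dots,a_r)$ the type of $\ell$, and
$$\delta(E,\ell)=c_2(E)-\sum_{i<j}a_ia_j$$
the defect of $E$ along $\ell$. The type of a general line is the generic type of $E$.}

\head{Remark.}
Let $r\leq n$ and $\mu=c_1(E)/r$. Since $\sum a_i=\sum\alpha_i$, we have
\begin{equation}\label{defect}
2\delta(E,\ell)=\sum(a_i-\mu)^2-\sum(\alpha_i-\mu)^2
\leq\frac r4(a_1-a_r)^2+\sum(\im\alpha_i)^2 .
\end{equation}

We begin with an effective form of the Babylonian tower theorem. The next two
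statements use only classical arguments, for which see \cite{EF} and \cite{BV},
\cite{Ty}, \cite{Sa} respectively; a different effective form is in \cite{CT}. We
give the proofs because we need the bound to be linear in the defect.

\head{Lemma 2.2.}
{\em Let $\ell$ be a line of type $(a_1,\dots,a_r)$ and let $\delta=\delta(E,\ell)$.
\begin{enumerate}
\item[1)] We have $\delta\geq0$, with equality if and only if $E$ splits.
\item[2)] If a line of type $(a'_1,\dots,a'_r)$ meets $\ell$, then
$a'_r\geq a_r-\delta$ and $a'_1\leq a_1+\delta$.
\end{enumerate}}

\head{Proof.}
By (A) we may restrict to a plane containing the lines in question, so let $n=2$. Put
$N=H^1_*(E)$ and let $h$ be an equation of $\ell$. The kernel of $h:N_{t-1}\to N_t$
is the cokernel of $H^0(E(t))\to H^0(E(t)|_\ell)$. Summing over all degrees, we get
$$h^0(E(t))=\sum_i\binom{a_i+t+2}{2}-\dim(0:_Nh)\qquad\mbox{for }t\gg0 .$$
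By Riemann--Roch, $\dim(0:_Nh)=\delta$. As $N$ has finite length, 1) follows from (A).
It also follows that $N$ is a direct sum of $\delta$ cyclic graded $\CC[h]$-modules,
so $\dim N_t\leq\delta$ for all $t$.

Put $t_0=-a_r$. For $t\geq t_0-1$ we have $H^1(E(t)|_\ell)=0$. Hence $H^2(E(t))=0$ for
$t\geq t_0-2$, and $N_{t-1}\to N_t$ is surjective for $t\geq t_0$. Suppose that it is
injective for some $t\geq t_0$. Then $H^0(E(t))\to H^0(E(t)|_\ell)$ is surjective. The
same holds in all higher degrees, because $H^0_*(E|_\ell)$ is generated in degrees at
most $t_0$. Hence $N_{t-1}=0$. Thus $\dim N_t$ decreases strictly from $t=t_0-1$ until
it is zero, and $N_{t_0+\delta-1}=0$. So $E$ is $(t_0+\delta)$-regular and
$E(\delta-a_r)$ is globally generated. This gives $a'_r\geq a_r-\delta$. The other
inequality follows by applying this to $E^*$, which has the same defect. \stopproof

\head{Proposition 2.3.}
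{\em Suppose that $E$ does not split. Then for every line $\ell_0$, of type
$(b_1,\dots,b_r)$, we have
$$n-1\leq\frac{r^2}{4}\bigl(b_1-b_r+2\delta(E,\ell_0)\bigr).$$}

\head{Proof.}
Fix $z\in\ell_0$. The lines through $z$ form a $\PP^{n-1}$, on which the partial sums
$a_1+\dots+a_j$ of the type are upper semicontinuous. Choose a line $\ell$ through $z$
for which the sum of these partial sums is maximal, and let $a=(a_1,\dots,a_r)$ be its
type. By maximality, the lines of type $a$ through $z$ form a closed subset of
$\PP^{n-1}$. Near $\ell$, the family of restrictions of $E$ is induced from the
semiuniversal deformation of $E|_\ell$. So this closed subset has a component $T$
with
$$\dim T\geq n-1-h^1(\ell,\mathcal End\,E|_\ell)=n-1-\sum_{a_i>a_j}(a_i-a_j-1).$$

Give $T$ its reduced structure. Since the type is constant, the Harder--Narasimhan
filtrations on the lines of $T$ form a filtration by subbundles on the total space
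of the family. Taking fibres at $z$ defines a morphism from $T$ to a variety of
partial flags in $E_z$. The dimension of that variety is the number of pairs $(i,j)$
with $a_i>a_j$.

Suppose that $n-1>\sum_{i<j}(a_i-a_j)$. Then some fibre of this morphism contains a
complete curve. Let $C$ be its normalization, $p:\Sigma\to C$ the family of lines,
and $f:\Sigma\to\PP^n$ the natural map, whose image is a surface. The graded pieces of
the filtration of $f^*E$ have the form $f^*\OO(u)\otimes p^*U_u$, where $u$ runs over
the distinct entries of $a$ and $U_u$ is a bundle on $C$. The flag is constant along
the section of $p$ that is contracted to $z$, so each $U_u$ is trivial. Therefore
$c_2(E)=\sum_{i<j}a_ia_j$, and $E$ splits by (2.2.1). This is a contradiction. Hence
$$n-1\leq\sum_{i<j}(a_i-a_j)=\sum_jj(r-j)(a_j-a_{j+1})\leq\frac{r^2}4(a_1-a_r),$$
and (2.2.2) finishes the proof. \stopproof

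\vspace{4mm}
We can now state the central result of the paper.

\head{Theorem 2.4.}
{\em Let $r\geq2$ and $n\geq r^5$. Let $E$ be a nef vector bundle of rank $r$ on
$\PP^n$ with
$$c_1(E)\leq\frac{n^{3/2}}{r^5\log n}.$$
Then $E$ splits.}

\vspace{4mm}
To apply (2.3) we have to control both terms on the right of (\ref{defect}). The next
lemma deals with the Chern roots. In rank two it is the estimate used in \cite{HS}.

\head{Lemma 2.5.}
{\em Let $E$ be nef of rank $r$ and let $n\geq4r^2$. Then
$$\sum_i|\im\alpha_i|\leq\frac{4r^2c_1(E)}{n}.$$}

\head{Proof.}
Let $\rho\leq r$ be the degree of $f=\sum c_i(E)z^i$. We may assume $\rho\geq2$. Put
$p=\lfloor n/r\rfloor$. A minor of order at most $p$ of $(c_{j-i}(E))$ is either
identically zero or a skew Schur polynomial in the $\alpha_i$ of degree at most
$pr\leq n$. A skew Schur polynomial is a sum of Schur polynomials, so the minor is
non-negative by (C). The zeros of $f$ are the numbers $-1/\alpha_i$ with
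$\alpha_i\neq0$. For these, (E) gives
$$|\arg\alpha_i|\leq\frac{\pi(\rho-1)}{\rho+p-1}\leq\frac{\pi r}{p+1}
\leq\frac{\pi r^2}{n}\leq\frac\pi4 .$$
Since $\tan\theta\leq4\theta/\pi$ on $[0,\pi/4]$, we obtain
$|\im\alpha_i|\leq(4r^2/n)\re\alpha_i$. Now sum over $i$. \stopproof

\vspace{4mm}
The second lemma shows that the subsheaf in (B) is a subbundle when the gap is wide.

\head{Lemma 2.6.}
{\em Let $E$ be nef of generic type $(b_1,\dots,b_r)$. Fix $j$ with $1\leq j<r$ and put
$$g=b_j-b_{j+1},\qquad B=b_1+\dots+b_j,\qquad e=j(r-j),\qquad m=n-e .$$
Assume $g\geq2$ and $m\geq1$. Then at least one of the following holds.
\begin{enumerate}
\item[1)] $E$ has a subbundle whose restriction to a general line is
$\bigoplus_{i\leq j}\OO(b_i)$.
\item[2)] We have
$B^{m-1}\leq\binom{n-1}{e-1}(B-g)^m$, and consequently
$g\leq\dfrac Bm\log(Bn^{e-1})$.
\end{enumerate}}

\head{Proof.}
All $b_i$ are non-negative, so $B\geq g>0$. The determinant of the subsheaf in (B)
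gives a section $x$ of $(\bigwedge^jE)(-B)$. Its values are decomposable, and its zero
set $Z$ misses a general line. Outside $Z$ it defines a subbundle $F\subset E$ of rank
$j$. If $Z=\emptyset$ we are in case 1), so assume $Z\neq\emptyset$.

Locally, $x$ is a map to the affine cone over a Grassmannian of dimension $e$. The
vertex of this cone is cut out set-theoretically by $e+1$ linear forms. Hence
$\dim Z\geq n-e-1=m-1$.

Let $\pi:Y\to\PP^n$ be the Grassmann bundle of quotients of $E$ of rank $j$. Let $L$
be the determinant of the universal quotient and $H$ the pull-back of the hyperplane
class. Both are nef. The section $x$ defines an effective divisor $V$ on $Y$ of class
$L-BH$, and $V$ contains $\pi^{-1}(Z)$. Put
$$s_i=L^{i+e}H^{n-i}\quad(0\leq i\leq n),\qquad
v_i=V\cdot L^{i+e-1}H^{n-i}=s_i-Bs_{i-1}\quad(1\leq i\leq n).$$
Here $s_0>0$ is the degree of the Grassmannian. Since every $v_i$ is non-negative,
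\begin{equation}\label{lower}
s_{m-1}\geq B^{m-1}s_0 .
\end{equation}

\head{Claim 1:} $v_m\geq s_{m-1}$.

\vspace{2mm}
Choose an irreducible closed $Z_1\subseteq Z$ of dimension $m-1$ and a point
$y\notin Z$. Let $W$ be the cone over $Z_1$ with vertex $y$. Then $\dim W=m$ and
$\deg W\leq\deg Z_1$. The variety $\pi^{-1}(W)$ is not contained in $V$, because
$x(y)\neq0$. So $V$ cuts out on it an effective divisor, which has $\pi^{-1}(Z_1)$ as a
component. Intersecting with $L^{m+e-1}$ gives $(\deg W)\,v_m\geq(\deg Z_1)\,s_{m-1}$.
This proves the claim.

\head{Claim 2:} $v_m\leq\binom{n-1}{e-1}(B-g)^ms_0$.

\vspace{2mm}
Let $\ell$ be a general line, $\Lambda\cong\PP^m$ a linear space containing it, and
$V_\Lambda=V\cap\pi^{-1}(\Lambda)$. Over $\Lambda\setminus Z$ the pair $(E,F)$ is
locally trivial. There $V_\Lambda$ is a locally trivial fibration whose fibre is the
Schubert divisor $V_0$, defined by the vanishing of the Pl\"ucker coordinate
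$p_{1\dots j}$. The set $Z\cap\Lambda$ misses $\ell$, so it contains no divisor of
$\Lambda$. It follows that the Cartier divisor $V_\Lambda$ of $\pi^{-1}(\Lambda)$ is
integral. It has dimension $n-1$, and $v_m=L^{n-1}\cdot V_\Lambda$.

For $p\gg0$ put $\mathcal G_p=\pi_*(L^{\otimes p}|_{V_\Lambda})$. This sheaf is torsion
free on $\Lambda$. Near $\ell$ it is locally free of rank
$$R_p=h^0(V_0,\OO(p))=\frac{s_0\,p^{e-1}}{(e-1)!}+O(p^{e-2}).$$
The space $H^0(V_0,\OO(p))$ has a basis of monomials in the Pl\"ucker coordinates
$p_I$ with $I\neq\{1,\dots,j\}$. Choose a splitting $E|_\ell=\bigoplus\OO(b_i)$; then
$F|_\ell$ is the sum of the first $j$ terms. The coordinate $p_I$ corresponds to a
summand of $\bigwedge^jE|_\ell$ of degree $\sum_{i\in I}b_i\leq B-g$. So the basis of
monomials exhibits $\mathcal G_p|_\ell$ as a direct sum of $R_p$ line bundles of
degree at most $p(B-g)$.

Filter $H^0(\Lambda,\mathcal G_p)$ by the order of vanishing along $\ell$. The
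filtration is separated since $\mathcal G_p$ is torsion free. Its $q$-th quotient
embeds in $H^0\bigl(\ell,\mathcal G_p|_\ell\otimes S^q(\OO(-1)^{m-1})\bigr)$. Summing
over $q$ gives
$$h^0(V_\Lambda,L^{\otimes p})\leq R_p\binom{p(B-g)+m}{m}.$$
The claim follows from (D) by letting $p\to\infty$.

\vspace{3mm}
The two claims and (\ref{lower}) give the first inequality of 2). That inequality
implies
$$1\leq Bn^{e-1}(1-g/B)^m\leq Bn^{e-1}\exp(-gm/B),$$
which is the second. \stopproof

\head{Proof of (2.4).}
Let $(b_1,\dots,b_r)$ be the generic type of $E$ and put
$$\lambda=\frac{c_1(E)\log n}{n}\leq\frac{\sqrt n}{r^5}.$$
Call an index $j$ \emph{wide} if $b_j-b_{j+1}>1+2\bigl(j(r-j)+1\bigr)\lambda$. In the
notation of (2.6) we have $B\leq c_1(E)\leq n^2$ and $m\geq n/2$. So (2.6.2) would give
$g\leq2(e+1)\lambda$. Hence each wide index gives a subbundle as in (2.6.1). These
subbundles are nested on general lines, and therefore everywhere. By (A) it suffices to
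show that each graded piece $G$ of the resulting filtration splits.

The generic type of $G$ is a block of consecutive $b_i$ with no wide index inside it.
Let $S$ be the difference between its largest and smallest entries. Since
$\sum_{j=1}^{r-1}(j(r-j)+1)=(r^3-r)/6+r-1\leq r^3/4$, we have
$$S\leq r+\frac{r^3\lambda}{2}\leq r+\frac{\sqrt n}{2r^2}.$$
As $r\leq n$, the Chern polynomial of $E$ is the product of those of the graded
pieces. So the Chern roots of $G$ are among those of $E$. By (\ref{defect}) and (2.5),
the defect $\delta$ of $G$ along a general line satisfies
$$2\delta\leq\frac{rS^2}{4}+\frac{16r^4\lambda^2}{(\log n)^2}.$$
Using $n\geq r^5\geq32$, we find
$$\frac{r^2S}{4}\leq\frac{r^3}{4}+\frac{\sqrt n}{8}\leq\frac n{16}+\frac n{40},\qquad
\frac{r^3S^2}{16}\leq\frac{r^5}{8}+\frac{n}{32r}\leq\frac n8+\frac n{64},\qquad
\frac{4r^6\lambda^2}{(\log n)^2}\leq\frac{n}{48}.$$
Adding these gives $\frac{r^2}{4}(S+2\delta)<n/2<n-1$. The rank of $G$ is at most $r$,
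so $G$ splits by (2.3). \stopproof

\vspace{4mm}
A first consequence extends the splitting theorem of \cite{APW} to every rank, for
large $n$.

\head{Corollary 2.7.}
{\em Let $E$ have rank $r\geq2$ and assume $\sqrt n/\log n\geq2r^5$. If $-K_{\PP(E)}$ is
nef, in particular if $\PP(E)$ is a Fano manifold, then $E$ splits.}

\head{Proof.}
With $\xi=c_1(\OO_{\PP(E)}(1))$ we have $-K_{\PP(E)}=r\xi+(n+1-c_1(E))H$. Hence $E(t)$ is
nef for $t=\lceil(n+1-c_1(E))/r\rceil$. The assumption gives $n\geq r^5$ and
$c_1(E(t))\leq n+r\leq2n\leq n^{3/2}/(r^5\log n)$. Now apply (2.4). \stopproof

\section{Splitting of $k$-Buchsbaum bundles and complete intersections}

The regularity bound for $k$-Buchsbaum modules in \cite{NS} and \cite{MV}, (2.11),
shows that a $k$-Buchsbaum bundle $E$ of generic type $(b_1,\dots,b_r)$ becomes
globally generated after a twist by $k(n-1)-b_r$. This does not bound the first Chern
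class of the twist, since $b_1-b_r$ is arbitrary. We therefore need a filtered version,
which comes from the same kind of spectral sequence as in \cite{MV}.

\head{Lemma 3.1.}
{\em Let $E$ be a $k$-Buchsbaum bundle of rank $r$ on $\PP^n$. Then $E$ has a filtration
by subbundles in which each graded piece has a globally generated twist with first
Chern class at most $k(n-1)r(r+1)$.}

\head{Proof.}
Put $K=k(n-1)$, and let $\ell$ be any line, of type $(a_1,\dots,a_r)$. The Koszul
resolution of $\OO_\ell$ gives a spectral sequence of graded modules with first page
$$H^q_*(E)(-p)^{\oplus\binom{n-1}{p}}\ \Longrightarrow\ H^{q-p}_*(E|_\ell),
\qquad 0\leq p\leq n-1 .$$
So the cokernel of $H^0_*(E)\to H^0_*(E|_\ell)$ has a filtration with $n-1$ quotients,
which are subquotients of the terms with $p=q=1,\dots,n-1$. Therefore $\m^K$
annihilates this cokernel.

For a point $y$, let $\rho_y(t)$ be the rank of the evaluation map
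$H^0(E(t))\to E(t)_y$. Let $y\in\ell$ and let $h$ be a linear form with $h(y)\neq0$. If
$a_i+t\geq K$, then $h^{a_i+t}$ times the generator of the summand $\OO(a_i)$ lifts to
$\PP^n$. On the other hand, $\rho_y(t)$ is at most its value at a general point, and
that value can be bounded on a general line. With $(b_1,\dots,b_r)$ the generic type, we
get
\begin{equation}\label{rank}
\#\{i;\ a_i+t\geq K\}\ \leq\ \rho_y(t)\ \leq\ \#\{i;\ b_i+t\geq0\}.
\end{equation}
Taking $t=K-a_j$ shows that $a_j\leq b_j+K$. By Serre duality $E^*$ is also
$k$-Buchsbaum, so $a_j\geq b_j-K$ as well. This holds for every line and every $j$.

Let $J$ consist of $r$ and of all $j<r$ with $b_j-b_{j+1}>2K$. For $j\in J$ put
$t_j=2K-b_j$. Then $a_j+t_j\geq K$ on every line, and $b_{j+1}+t_j<0$ if $j<r$. By
(\ref{rank}) we have $\rho_y(t_j)=j$ at every point $y$. Thus the global sections of
$E(t_j)$ generate a subbundle $F_j(t_j)$ of rank $j$. On a general line $F_j$ is
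$\bigoplus_{i\leq j}\OO(b_i)$. So the $F_j$ are nested, and $F_r=E$.

Put $F_0=0$, and let $j'<j$ be consecutive elements of $J\cup\{0\}$. Then
$(F_j/F_{j'})(t_j)$ is globally generated, and its first Chern class is
$$\sum_{i=j'+1}^{j}(b_i-b_j+2K)\leq\sum_{i=j'+1}^{j}2K(j-i+1)\leq Kr(r+1).$$
This proves the lemma. \stopproof

\head{Theorem 3.2.}
{\em Let $k\geq1$ and $r\geq2$, and assume
$$\frac{\sqrt n}{\log n}\geq2kr^7 .$$
Then every $k$-Buchsbaum vector bundle of rank $r$ on $\PP^n$ splits.}

\head{Proof.}
The assumption gives $n\geq r^5$ and
$$k(n-1)r(r+1)\leq2kr^2n\leq\frac{n^{3/2}}{r^5\log n}.$$
Each graded piece in (3.1) has rank at most $r$, so it is a line bundle or it splits
by (2.4). Hence $E$ splits by (A). \stopproof

\vspace{4mm}
For the rest of this section let $X\subset\PP^n$, $n\geq6$, be a smooth subvariety of
codimension two and degree $d$. By the Barth--Larsen theorem,
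$\omega_X\cong\OO_X(c-n-1)$ for some integer $c$. Serre's construction gives a bundle
$E$ of rank two and an exact sequence
\begin{equation}\label{serre}
0\to\OO\to E\to\II_X(c)\to0 .
\end{equation}
We have $c_1(E)=c$ and $c_2(E)=d$. The restriction $E|_X$ is the normal bundle of $X$,
which is ample, so $c>0$. The variety $X$ is a complete intersection if and only if $E$
splits. For these facts see \cite{H1} and \cite{OSS}, I.5.

\head{Corollary 3.3.}
{\em Suppose that $\m^kH^i_*(\II_X)=0$ for $1\leq i\leq n-2$, where $k\geq1$. If
$\sqrt n/\log n\geq256k$, then $X$ is a complete intersection.}

\head{Proof.}
By (\ref{serre}), $\m^k$ annihilates $H^i_*(E)$ for $1\leq i\leq n-2$. As
$E^*\cong E(-c)$, Serre duality gives the same for $i=n-1$. Now apply (3.2) with
$r=2$. \stopproof

\vspace{4mm}
In rank two the estimates of Section 2 can be carried out on $X$ alone, and the
logarithm disappears. No assumption on the cohomology is needed.

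\head{Theorem 3.4.}
{\em Let $X\subset\PP^n$, $n\geq30$, be smooth of codimension two and not a complete
intersection. Then every hypersurface containing $X$ has degree at least $n^{3/2}/5$,
and
$$c\geq\frac25\,n^{3/2},\qquad d>\frac{n^3}{25}.$$}

\head{Proof.}
Let $(b_1,b_2)$ be the generic type of $E$. Put $S=b_1-b_2$ and $\delta=d-b_1b_2$. By
(2.2) and (2.3),
\begin{equation}\label{two}
\delta\geq1,\qquad S+2\delta\geq n-1 .
\end{equation}
If $H^0(\II_X(s))\neq0$, then $H^0(E(s-c))\neq0$ by (\ref{serre}), and so
$s\geq c-b_1=b_2$. Hence all three assertions follow once we show that
$b_2\geq n^{3/2}/5$.

Let $h_i$ be the complete symmetric polynomial of degree $i$ in the Chern roots. Thus
$h_{-1}=0$, $h_0=1$ and $h_i=ch_{i-1}-dh_{i-2}$. Put $M=n-2$. On $\PP(E|_X)$ the
tautological class $\xi$ is ample, and $\xi^{i+1}H^{M-i}=dh_i$ for $0\leq i\leq M$. In
particular these $h_i$ are non-negative.

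\vspace{2mm}
\noindent{\em Case $S\leq1$.} Write the Chern roots as $\alpha_1,\alpha_2$ and put
$y=|\im\alpha_1|$. By (\ref{defect}) and (\ref{two}) we have $n-1\leq3/2+2y^2$. Hence
$y\geq0.677\sqrt n$. The roots are therefore conjugate, with arguments $\pm\theta$,
$0<\theta<\pi/2$, and $h_i=d^{i/2}\sin((i+1)\theta)/\sin\theta$. As in \cite{HS}, the
inequalities $h_0,\dots,h_M\geq0$ force $\theta\leq\pi/(n-1)$. For $n\geq30$ this gives
$\cot\theta\geq0.305\,n$. Therefore
$$b_2\geq\frac c2-\frac12=y\cot\theta-\frac12\geq0.206\,n^{3/2}-\frac12
\geq\frac{n^{3/2}}5 .$$

\vspace{2mm}
\noindent{\em Case $S\geq2$.} By (B) there is a non-zero section $x$ of $E(-b_1)$. Since
$b_1>0$, its image $f\in H^0(\II_X(b_2))$ under (\ref{serre}) is non-zero. So
$b_2\geq1$, and $f$ is an equation of $X$ of least degree. If $x$ vanished on $X$, then
$f$ would be a section of $\II_X^2(b_2)$. Its partial derivatives would then be
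equations of $X$ of smaller degree, not all zero. Hence $x|_X\neq0$, and $\xi-b_1H$ is
effective on $\PP(E|_X)$. It follows that
$$v_i:=h_i-b_1h_{i-1}\geq0\qquad(0\leq i\leq M).$$

The recursion for $h_i$ gives $v_i=b_2v_{i-1}-\delta h_{i-2}$ for $i\geq1$. Put
$u_i=v_i/b_2^i$ and $\eta_i=h_i/b_2^i$. Then $u_0=\eta_0=1$, $\eta_{-1}=0$, and
$$\eta_i=\frac{b_1}{b_2}\,\eta_{i-1}+u_i,\qquad
u_{i-1}-u_i=\frac{\delta}{b_2^2}\,\eta_{i-2}\qquad(1\leq i\leq M).$$
The first relation shows that $\eta_i$ is increasing, that $\eta_i\geq(b_1/b_2)^i$, and
that $\eta_i\geq u_0+\dots+u_i$. The second then shows that $u_0,\dots,u_M$ is concave.
As $u_M\geq0$, we get $u_i\geq1-i/M$. Summing the second relation gives
$\delta\sum_{i=0}^{M-2}\eta_i\leq b_2^2$. Moreover
$$\sum_{i=0}^{M-2}\eta_i\geq\sum_{p=0}^{M-2}(M-1-p)\Bigl(1-\frac pM\Bigr)
=\frac{M^2-1}{3}.$$
Together with $\eta_{M-2}\geq(b_1/b_2)^{M-2}$ and $\delta\geq1$, this yields
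$$\delta\leq\frac{3b_2^2}{(n-1)(n-3)},\qquad
\Bigl(1+\frac S{b_2}\Bigr)^{n-4}\leq b_2^2 .$$

Suppose that $b_2<n^{3/2}/5$. For $n\geq30$ the first inequality gives
$2\delta\leq0.28\,n$. The number $w=3\log n/(n-4)$ is at most $0.4$, so
$\exp(w)-1\leq5w/4$. The second inequality therefore gives
$$S\leq b_2\bigl(\exp(w)-1\bigr)\leq\frac34\cdot\frac{\sqrt n\,\log n}{n-4}\cdot n
\leq0.54\,n ,$$
since $\sqrt n\log n/(n-4)$ is decreasing for $n\geq30$. Hence
$S+2\delta\leq0.82\,n<n-1$, contrary to (\ref{two}). \stopproof

\head{Remark.}
For all $n\geq30$ we have $n^3/25>(n-1)(n+5)$ and $n^{3/2}/5>n+2$. So in its range
(3.4) improves the bounds of \cite{HS} and \cite{Ra} quoted in the introduction.

\section{Examples and open problems}

The first example shows that (3.2) and (2.7) need a hypothesis relating $r$ and $n$,
and that equality can occur in (2.3).

\head{Example 4.1.}
Let $n\geq3$ be odd, and let $N$ be a null correlation bundle on $\PP^n$ (\cite{OSS},
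I.4.2). It has rank $n-1$ and is the cohomology of a monad
$\OO(-1)\to\OO^{n+1}\to\OO(1)$. Its only non-zero intermediate cohomology modules are
$H^1_*(N)$ and $H^{n-1}_*(N)$, and both have length one. So $N$ is $1$-Buchsbaum and
does not split. Since $c_1(N)=0$ and $N(1)$ is globally generated, $\PP(N)$ is a Fano
manifold. For $n=3$ a general line has type $(0,0)$ and defect $1$, and both sides of
(2.3) are equal to $2$.

\vspace{4mm}
The second example shows that equality can occur in (2.6.2), with arbitrarily large
gaps.

\head{Example 4.2.}
Let $y\in\PP^2$ and $g\geq2$. Serre's construction gives a bundle $E$ with an exact
sequence
$$0\to\OO(g+1)\to E\to\II_y(1)\to0 .$$
It is globally generated, of generic type $(g+1,1)$, and it does not split. So (2.6.1)
fails. Here $e=m=1$ and $B-g=1$, and both sides of the first inequality in (2.6.2) are
equal to $1$.

\vspace{4mm}
Our arguments leave the following questions open.

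\head{Problem 1.}
Fix $k$. Does every $k$-Buchsbaum bundle of rank at most $n-2$ on $\PP^n$ split when
$n$ is large? By (4.1) this would be the optimal range. Theorem (3.2) reaches only
ranks of order $n^{1/14}$, up to a logarithmic factor.

\head{Problem 2.}
Can the exponent $3/2$ in (2.4) and (3.4) be raised? It arises because the defect is
roughly quadratic in $c_1/n$, while (2.3) applies only to defects of order at most
$n$.

\end{document}
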